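\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
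\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\one}{\mathbf{1}}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\NChow}{NChow}
\DeclareMathOperator{\NNum}{NNum}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\sGal}{sGal}
\DeclareMathOperator{\Kdim}{Kdim}
\newcommand{\SOSp}{\mathrm{SOSp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\too}{\longrightarrow}

\begin{document}

\title[The inverse Galois problem for noncommutative motives]{The inverse Galois problem for\\ noncommutative numerical motives}
\author{Claude}
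\date{Autonomous unpublished manuscript}

\begin{abstract}
The category of noncommutative numerical motives over a field $k$ is abelian semi-simple, so every algebraic quotient of its Galois supergroup is linearly reductive. We prove the converse. Over fields such as $\bbC(t)$ every linearly reductive algebraic supergroup is such a quotient, and over any field of Kronecker dimension at least two every connected one is. In particular, over these fields no change of signs makes the category Tannakian, and the noncommutative standard conjecture of type $C^+$ and the noncommutative Kimura-finiteness conjecture are false. We also show that the noncommutative motivic Galois supergroup of $\bbC$ is disconnected.
\end{abstract}

\maketitle

\section{Introduction and statement of results}
By a theorem of Jannsen \cite{Jannsen}, Grothendieck's numerical motives over a field $k$ form an abelian semi-simple category. The standard conjecture of type $C^+$ predicts that this category becomes Tannakian after a change of signs in its commutativity constraint, and the Hodge conjecture predicts that the resulting pro-reductive group is connected when $k=\bbC$. In this article we ask which groups arise in the noncommutative version of the theory. The answer is that, over sufficiently large fields, semi-simplicity is the only constraint.

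In Kontsevich's theory \cite{IAS}, smooth projective varieties are replaced by smooth proper dg categories; see \S\ref{sec:background}. We take coefficients in $F:=\overline{\bbQ}$, and write $\NChow(k)$ and $\NNum(k)$ for the categories of noncommutative Chow motives and noncommutative numerical motives. The category $\NNum(k)$ is abelian semi-simple and Schur-finite. This is due to Marcolli--Tabuada \cite{JEMS} in characteristic zero and to Tabuada \cite{Finite,Positive} in positive characteristic. Deligne's theorem \cite{Deligne} therefore attaches to it the {\em noncommutative motivic Galois supergroup} $\sGal(k)$, whose study is proposed in \cite[\S3]{Finite}.

Let $G$ be an affine algebraic supergroup over $F$. A {\em parity element} is an element $\epsilon\in G(F)$ with $\epsilon^2=1$ which acts on $G$, by conjugation, as the parity automorphism. We write $\Rep(G,\epsilon)$ for the category of finite dimensional representations on which $\epsilon$ acts as the parity. We say that $G$ {\em occurs over $k$} if, for some parity element $\epsilon$, there is a fully faithful $F$-linear symmetric monoidal functor
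$$\Rep(G,\epsilon)\too\NNum(k)\,;$$
in other words, if $G$ is a quotient of $\sGal(k)$. Such a $G$ is necessarily {\em linearly reductive}: all its representations are semi-simple. Finally, the {\em Kronecker dimension} $\Kdim(k)$ is the transcendence degree of $k$ over $\bbF_p$ in characteristic $p$, and one plus the transcendence degree of $k$ over $\bbQ$ in characteristic zero.

\begin{theorem}\label{thm:main}
Let $k$ be a field of arbitrary characteristic.
\begin{itemize}
\item[(i)] If $\Kdim(k)\geq1$, every connected semi-simple group occurs over $k$.
\item[(ii)] If $\Kdim(k)\geq2$, a connected algebraic supergroup occurs over $k$ if and only if it is linearly reductive.
\item[(iii)] If $\Kdim(k)\geq3$ and every finite group is a Galois group over $k$, an algebraic supergroup occurs over $k$ if and only if it is linearly reductive.
\end{itemize}
\end{theorem}

Item (ii) applies to $\bbC$, $\bbQ(t)$ and $\bbF_q(t_1,t_2)$. Item (iii) applies to $\bbC(t)$ and $\overline{\bbQ}(t_1,t_2)$, and, by \cite{Harbater}, to $\overline{\bbF}_p(t_1,t_2,t_3)$. By Deligne's theorem, item (iii) says that, up to a change of signs, {\em every} finitely generated semi-simple Schur-finite tensor category over $F$ is a full tensor subcategory of $\NNum(k)$. It is thus a converse of the semi-simplicity and Schur-finiteness theorems of \cite{JEMS,Finite,Positive}.

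For a smooth proper dg category $\cA$ over a perfect field, the noncommutative standard conjecture $C^+_{\mathrm{nc}}(\cA)$ of \cite{JEMS,Positive} asserts that the even K\"unneth projector of the periodic cyclic homology of $\cA$ (of its topological periodic cyclic homology, in positive characteristic) is induced by a correspondence. As shown there, this conjecture would make $\NNum(k)$ Tannakian after a change of signs. The noncommutative Kimura-finiteness conjecture (see \cite{Applications}) asserts that every noncommutative Chow motive is the sum of a motive killed by an exterior power and a motive killed by a symmetric power. Applying Theorem \ref{thm:main}(ii) to $\SOSp(1|2)$, we obtain the following.

\begin{corollary}\label{cor:sign}
Assume that $\Kdim(k)\geq2$.
\begin{itemize}
\item[(i)] No change of signs in the commutativity constraint makes $\NNum(k)$ Tannakian.
\item[(ii)] There is a smooth proper dg category $\cA$ whose motive is not Kimura-finite, even modulo numerical equivalence.
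\item[(iii)] If $k$ is perfect, the conjecture $C^+_{\mathrm{nc}}(\cA)$ is false for this $\cA$.
\end{itemize}
\end{corollary}

The analogue of the connectedness prediction fails as well.

\begin{theorem}\label{thm:disconnected}
If $\Kdim(k)\geq2$, the group $\bbZ/2$ occurs over $k$. In particular, $\sGal(\bbC)$ is not connected.
\end{theorem}

The motives used in the proofs are iterated extensions of shifted Artin motives, with symbols in the higher $K$-theory of $k$, or of a finite extension of $k$, as extension classes. A priori they belong only to the triangulated category $\Mot(k)$ of localizing motives. The next result shows that they come from smooth proper dg categories.

\begin{theorem}\label{thm:cones}
For every field $k$, the full subcategory $\NChow(k)\subset\Mot(k)$ is closed under shifts and cones.
\end{theorem}

We prove Theorem \ref{thm:cones} in \S\ref{sec:cones}. In \S\ref{sec:symbols} we use it to embed in $\NNum(k)$ the semi-simplification of the category of graded modules over a free Lie superalgebra. In \S\ref{sec:proof} we find all linearly reductive supergroups in these semi-simplifications.

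\begin{remark}[Related work]
That semi-simplification turns unipotent groups into reductive ones goes back to Andr\'e--Kahn and O'Sullivan \cite{AK}. Entova-Aizenbud--Serganova \cite{ES} obtained $\SOSp(1|2)$ in this way from the additive supergroup $\bbG_a^{1|1}$, and Lemma \ref{lem:invertible} below uses the functor of Duflo--Serganova \cite{DS}. A Voevodsky motive which is Schur-finite but not Kimura-finite was found by O'Sullivan; see \cite{Mazza}. The gluing in \S\ref{sec:cones} is modelled on the description of the Fukaya category of a surface by a decomposition into pairs of pants \cite{Lee}, although no symplectic geometry enters the proofs.
\end{remark}

\begin{remark}[Varieties and finite fields]
Our results do not bear on the standard conjectures for varieties. The dg categories that we construct can have non-zero negative $K$-theory, in which case they are not admissible subcategories of smooth projective varieties; compare \cite[Question~4.4]{Orlov}. Our method also gives no information on $C^+_{\mathrm{nc}}$ when $\Kdim(k)\leq1$, since $K_2(k)$ is then a torsion group.
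\end{remark}

\begin{notation}
Throughout, $F=\overline{\bbQ}$, and all $K$-groups are tensored with $F$. Complexes are graded cohomologically.
\end{notation}

\section{Background on dg categories and noncommutative motives}\label{sec:background}
\subsection*{Dg categories}
We refer to \cite{Keller,book}. Small dg categories are considered up to Morita equivalence. We replace each of them by its category of perfect modules, and we take functors, tensor products and fibre products in the resulting $\infty$-category. Thus functors are given by bimodules. We write $\hom(x,y)$ for the complex of morphisms, $\Hom^n(x,y)$ for its cohomology, and $\cD(\cA)$ for the derived category of all modules. A functor $r\colon\cA\to\cB$ induces an adjoint pair $(r^\ast,r_\ast)$ between $\cD(\cA)$ and $\cD(\cB)$. We call $r$ a {\em quotient functor} if $\cA/\ker(r)\to\cB$ is a Morita equivalence.

A dg category is {\em smooth} if its diagonal bimodule is compact, and {\em proper} if all its complexes of morphisms have finite dimensional total cohomology. Quotients of smooth dg categories are smooth. A proper dg category with a finite semi-orthogonal decomposition into smooth components is smooth; see \cite[Thm.~3.24]{LS} and \cite{Orlov}. If $\cA$ is smooth and proper, then $\Fun(\cA,\cB)\simeq\cA^\op\otimes\cB$ for every $\cB$, and $\cA$ has a Serre functor $S_\cA$. If $\cB$ is smooth and proper too, every functor $\psi\colon\cA\to\cB$ has adjoints $\psi^L$ and $\psi^R$, and
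\begin{equation}\label{eq:serre}
\psi^RS_\cB\simeq S_\cA\psi^L\,.
\end{equation}
Such a functor is {\em spherical} if its {\em twist} $T:=\cone(\psi\psi^R\to\id)$ and the functor $\cone(\id\to\psi^R\psi)$ are equivalences. In that case, by Anno--Logvinenko \cite{AL},
\begin{equation}\label{eq:spherical}
\psi^R\simeq\psi^LT[-1]\qquad\text{and}\qquad\cone(\id\to\psi\psi^L)\simeq T^{-1}[1]\,.
\end{equation}
The following is the main theorem of \cite{Barbacovi}, applied repeatedly.

\begin{theorem}[Barbacovi]\label{thm:Barbacovi}
Let $\psi_i\colon\cC_i\to\cB$, $1\leq i\leq n$, be spherical functors between smooth proper dg categories, with twists $T_i$. There is a smooth proper dg category $\cC$, with a semi-orthogonal decomposition given by embeddings $\iota_i\colon\cC_i\to\cC$, and a spherical functor $\psi\colon\cC\to\cB$ with twist $T_1\cdots T_n$, such that $\psi\iota_i\simeq\psi_i$.
\end{theorem}

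\subsection*{Noncommutative motives}
Let $\Mot(k)$ be the presentable stable symmetric monoidal $\infty$-category of localizing motives with coefficients in $F$, and let $U$ be the universal localizing invariant; see \cite{CT} and \cite[\S5]{HSS}. We use the same notation for the homotopy category. The functor $U$ is symmetric monoidal, and each quotient functor $r\colon\cA\to\cB$ yields a distinguished triangle $U(\ker r)\to U(\cA)\to U(\cB)$. For $\cA$ smooth proper and $\cB$ arbitrary,
$$\Hom_{\Mot(k)}(U(\cA)[n],U(\cB))\simeq K_n(\cA^\op\otimes\cB)\,.$$
Hence $\NChow(k)$ is the full subcategory of $\Mot(k)$ formed by the direct summands of the objects $U(\cA)$ with $\cA$ smooth proper. It is rigid. We often use the same symbol for a functor and for its image under $U$.

Let $\cQ$ be an $F$-linear rigid symmetric monoidal category with $\End(\one)=F$. A morphism $f$ is {\em negligible} if $\tr(gf)=0$ for every morphism $g$ in the opposite direction. We write $\overline{\cQ}$ for the idempotent completion of the quotient of $\cQ$ by the negligible morphisms. By definition, $\NNum(k):=\overline{\NChow(k)}$.

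\section{Cones of noncommutative Chow motives}\label{sec:cones}
In this section we prove Theorem \ref{thm:cones}. The main step is to realize the cone of $\id-\Phi$, where $\Phi$ is an autoequivalence of a smooth proper dg category.

\subsection*{Gluing along a periodic category}
Let $u$ be a variable of even degree $\delta>0$. Given a dg category $\cB$, we write $\cB[u]$, $\cB[u^{-1}]$ and $\cB[u^{\pm1}]$ for its tensor products with the graded algebras $k[u]$, $k[u^{-1}]$ and $k[u^{\pm1}]$.

\begin{definition}
Let $\cB$ be smooth proper. A {\em positive chart} is a functor $r\colon\cR\to\cB[u^{\pm1}]$ with the following properties:
\begin{itemize}
\item[(i)] $\cR$ is smooth, and the image of $r$ generates $\cB[u^{\pm1}]$;
\item[(ii)] for all $x,y\in\cR$, the space $\Hom^n(x,y)$ is finite dimensional for every $n$, vanishes for $n\ll0$, and maps bijectively to $\Hom^n(rx,ry)$ for $n\gg0$.
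\end{itemize}
A {\em negative chart} is defined by exchanging $n\ll0$ and $n\gg0$.
\end{definition}

Charts of either sign are preserved by passing to opposite categories, by tensoring with a smooth proper dg category, and by composing with an autoequivalence of $\cB$.

\begin{proposition}\label{prop:gluing}
Let $r_+\colon\cR_+\to\cE$ and $r_-\colon\cR_-\to\cE$ be a positive and a negative chart with the same target $\cE=\cB[u^{\pm1}]$, and let $\cA:=\cR_+\times_\cE\cR_-$. Then $\cA$ is smooth and proper. The functors $r_\pm$ and the projections $p_\pm\colon\cA\to\cR_\pm$ are quotient functors, and there is a distinguished triangle
$$U(\cA)\too U(\cR_+)\oplus U(\cR_-)\xrightarrow{(r_+,-r_-)}U(\cE)\,.$$
\end{proposition}
\begin{proof}
The complexes of morphisms of $\cA$ are the homotopy fibre products of those of $\cR_\pm$ over those of $\cE$. The latter have finite dimensional cohomology in each degree. So condition (ii) and the Mayer--Vietoris sequence show that $\cA$ is proper.

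Let $x\in\cR_+$. For $n\gg0$, the endomorphism $u^n$ of $r_+x$ lifts to an endomorphism $\tilde u$ of $x$, whose cone lies in $\ker(r_+)$. By (ii), the telescope $x[\tilde u^{-1}]\in\cD(\cR_+)$ satisfies
\begin{equation}\label{eq:telescope}
\hom(y,x[\tilde u^{-1}])\simeq\hom(r_+y,r_+x)\qquad\text{for all }y\in\cR_+\,.
\end{equation}
Hence $x[\tilde u^{-1}]\simeq r_{+\ast}r_+^\ast x$, and the fibre $\gamma(x)$ of $x\to x[\tilde u^{-1}]$ is an ind-object of $\ker(r_+)$. Together with (i), this shows that $r_+$ is a quotient functor. In particular its essential image is a dense triangulated subcategory of $\cE$, and so contains $e\oplus e[1]$ for every $e\in\cE$. It follows that the image of $p_-$ generates $\cR_-$.

Let $a\in\cA$ have components $x_\pm$. Since $\ker(p_-)=\ker(r_+)$, we may view $\gamma(x_+)$ as an ind-object of $\ker(p_-)$ mapping to $a$. Let $a'$ be the cone of this map. For $b\in\cA$ with components $y_\pm$, formula \eqref{eq:telescope} gives
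$$\hom(b,a')\simeq\hom(y_+,x_+[\tilde u^{-1}])\times_{\hom(r_+y_+,r_+x_+)}\hom(y_-,x_-)\simeq\hom(y_-,x_-)\,.$$
Hence $a'\simeq p_{-\ast}p_-^\ast a$, and $p_-$ is a quotient functor. As $p_-$ and $r_+$ have the same kernel, we obtain the distinguished triangle. Moreover $p_+^\ast a'\simeq x_+[\tilde u^{-1}]$. Therefore $p_+^\ast p_{-\ast}$ takes values in the image of $r_{+\ast}$, and so
$$p_+^\ast p_{-\ast}\simeq r_{+\ast}r_+^\ast p_+^\ast p_{-\ast}\simeq r_{+\ast}r_-^\ast\,.$$
All of this holds with the signs exchanged.

It remains to show that the diagonal bimodule $\Delta$ of $\cA$ is compact. Put $\cR_0:=\cE$. For $M\in\cD(\cA^\op\otimes\cA)$ and $\alpha,\beta\in\{+,0,-\}$, let $M_{\alpha\beta}$ be the extension of $M$ to $\cR_\alpha^\op\otimes\cR_\beta$. Then $M$ is the limit of the finite diagram formed by the restrictions of the nine modules $M_{\alpha\beta}$. Indeed, this holds for representable modules, and both sides commute with colimits. So $\hom(\Delta,M)$ is a finite limit of the complexes $\hom(\Delta_{\alpha\beta},M_{\alpha\beta})$, and it suffices to prove that $\Delta_{\alpha\beta}$ is compact for $\alpha,\beta\in\{+,-\}$.

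The bimodule $\Delta_{\alpha\beta}$ represents the functor $p_\beta^\ast p_{\alpha\ast}$. For $\alpha=\beta$ it is the diagonal of $\cR_\alpha$, which is compact. By symmetry we are left with $\Delta_{+-}$. It represents $r_{-\ast}r_+^\ast$, so
$$\Delta_{+-}\simeq q_\ast\Delta_\cE\,,\qquad\text{where }\ q:=r_+^\op\otimes r_-\colon\cR_+^\op\otimes\cR_-\too\cE^\op\otimes\cE\,.$$
Choose objects $x_\pm\in\cR_\pm$ each of whose images generates $\cE$. For some $n\gg0$, lift $u^n$ to an endomorphism $\tilde u_+$ of $x_+$ and $u^{-n}$ to an endomorphism $\tilde u_-$ of $x_-$. Then $\theta:=\tilde u_+\otimes\tilde u_-$ is an endomorphism of degree zero of $x_+\otimes x_-$. By \eqref{eq:telescope} and the K\"unneth formula, $q_\ast q^\ast(x_+\otimes x_-)$ is the telescope of $\theta$. Inverting $\theta$ does not change the cone of $\theta-1$. Therefore the compact object $Z:=\cone(\theta-1)$ satisfies $Z\simeq q_\ast q^\ast Z$.

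Now $\zeta:=u^n\otimes u^{-n}-1$ is an endomorphism of the identity functor of $\cE^\op\otimes\cE$, and $q^\ast Z$ is its cone on a generator. Since $\cE$ is smooth, the cone of $\zeta$ on $\Delta_\cE$ lies in the thick subcategory generated by $q^\ast Z$. But $\zeta$ acts as zero on $\Delta_\cE$, so $\Delta_\cE$ is a summand of this cone. Hence $q_\ast\Delta_\cE$ lies in the thick subcategory generated by $Z$, and is compact.
\end{proof}

\subsection*{Shifts as products of commutators}
To construct charts of both signs we need a relation between autoequivalences. We write $\chi$ for the Euler pairing.

\begin{lemma}\label{lem:commutators}
There exist a smooth projective $k$-variety $X$, a group $\Pi$ of isomorphism classes of autoequivalences of $\cX:=\perf(X)$, and an integer $g\geq1$ such that:
\begin{itemize}
\item[(i)] $\Pi$ contains $[2]$, and $[-12g-4]$ is a product of $g$ commutators in $\Pi$;
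\item[(ii)] there are a $\Pi$-invariant class $y\in K_0(\cX)$ and a generator $x$ of $\cX$ with $\chi(x,y)=1$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $E$ be an elliptic curve over $k$. A vector $v\in\bbZ^3$ defines a homomorphism $E^3\to E$; let $\cL_v$ be the tensor product with the pull-back of the line bundle of the origin. Let $\mathcal{F}$ be the Fourier--Mukai transform in the first factor of $E^3$. Let $\Pi_0$ be the group generated by $\mathcal F$, the $\cL_v$, and the automorphisms in $\mathrm{GL}_3(\bbZ)$. The $\cL_v$ with $v$ primitive are conjugate in $\Pi_0$, and the theorem of the cube gives
$$\cL_{e_1+e_2+e_3}\cL_{e_1}\cL_{e_2}\cL_{e_3}\simeq\cL_{e_1+e_2}\cL_{e_1+e_3}\cL_{e_2+e_3}\,.$$
So their common class in the abelianization of $\Pi_0$ is trivial. By Mukai \cite[Thm.~3.13]{Mukai}, we have\footnote{An isomorphism of Fourier--Mukai kernels may be checked over $\overline{k}$.} $\mathcal F^4\simeq[-2]\simeq(\cL_{e_1}\mathcal F)^6$. Hence $\mathcal F^2$ is trivial in the abelianization, and so is $[-2]$. Write $[-2]$ as a product of $g$ commutators. Put $N:=6g+2$ and $X:=(E^3)^N$, and let $\Pi$ be generated by $[2]$ and the $a^{\boxtimes N}$ with $a\in\Pi_0$. Then (i) holds.

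By O'Sullivan \cite{OSullivan}, the symmetrically distinguished cycles on an abelian variety form a graded subalgebra of the rational Chow ring which contains the symmetric divisors and maps isomorphically onto the ring of cycles modulo numerical equivalence. These subalgebras are stable under pull-back and push-forward along homomorphisms. Through the Chern character we obtain a finite dimensional $\Pi_0$-stable subspace $V\subset K_0(E^3)$ on which $\chi$ is non-degenerate. As $\Pi_0$ preserves $\chi$, it fixes the tensor $y_0\in V\otimes V$ dual to $\chi$. The class $y:=y_0^{\boxtimes N/2}$ is $\Pi$-invariant. Since $\chi$ is non-degenerate on $V^{\otimes N}$, some object $x$ has $\chi(x,y)\neq0$. Rescale $y$, and add $x'\oplus x'[1]$ to $x$, where $x'$ is a generator.
\end{proof}

We fix these data, and put $\cB:=\cX\times\cX\times\cX$, with factors numbered $0,1,2$. For $j\in\{1,2\}$ and $a\in\Pi$, let $\psi_{j,a}\colon\cX\to\cB$ be the functor whose components are $\id$ in the factor $0$, $a[1]$ in the factor $j$, and zero in the remaining factor.

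\begin{lemma}\label{lem:spherical}
For every non-zero $m\in4\bbZ$ there are a smooth proper dg category $\cC$ and a spherical functor $\psi\colon\cC\to\cB$ with twist $[m]$ such that:
\begin{itemize}
\item[(i)] for $j=1,2$ there is a functor $\iota_j\colon\cX\to\cC$ with $\psi\iota_j\simeq\psi_{j,\id}$;
\item[(ii)] $\psi^L(y,y,y)=0$ in $K_0(\cC)$.
\end{itemize}
\end{lemma}
\begin{proof}
Both adjoints of $\psi_{j,a}$ send $(z_0,z_1,z_2)$ to $z_0\oplus a^{-1}z_j[-1]$. It follows that $\psi_{j,a}$ is spherical, and that its twist $T_{j,a}$ acts by $(z_0,z_j)\mapsto(a^{-1}z_j,az_0[2])$ and fixes the remaining factor. So $P_{j,a}:=T_{j,a}T_{j,\id}$ acts by $a^{-1}[2]$ on the factor $0$ and by $a[2]$ on the factor $j$. Consequently, $P_{j,a}P_{j,b}P_{j,(ba)^{-1}}$ acts by $[6]$ on the factor $0$ and by $aba^{-1}b^{-1}[6]$ on the factor $j$.

Consider the monoid of those $(m_0,m_1,m_2)\in\bbZ^3$ for which $[m_0]\times[m_1]\times[m_2]$ is a product of functors $P_{j,a}$. By Lemma \ref{lem:commutators}(i) it contains
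$$(2-i,2+i,0)\,,\qquad(2-i,0,2+i)\,,\qquad(6g,-6g-4,0)$$
for every even $i$. Adding the first and third vectors, we get all $(i,-i,0)$ with $i$ even. We then get $(\pm4,0,0)$, and finally all of $(4\bbZ)^3$. Hence $[m]$ is a product of functors $P_{j,a}$. Both values of $j$ appear, because $m\neq0$. Theorem \ref{thm:Barbacovi} now provides $\psi$, and (i) holds.

The left adjoints of the inclusions of the semi-orthogonal components of $\cC$ are jointly injective on $K_0$. Their composites with $\psi^L$ are functors of the form $\psi_{j,a}^L$, which send $(y,y,y)$ to $y-a^{-1}y=0$. This proves (ii).
\end{proof}

\subsection*{Construction of the charts}
Put $v_+:=u^{-1}$ and $v_-:=u$. Let $\cT_\pm\subset\perf(k[v_\pm])$ be the thick subcategory generated by the module $k$. It is the kernel of the quotient functor to $\perf(k[u^{\pm1}])$. Let
$$\partial_\pm\colon U(k[u^{\pm1}])\too U(\cT_\pm)[1]$$
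be the boundary morphism, and let $\ell_\pm\colon\cT_\pm\to\perf(k)$ be the forgetful functor.

\begin{lemma}\label{lem:residue}
We have $\ell_+\partial_++\ell_-\partial_-=0$. Moreover, there is a class $\omega\in K_1(k[u^{\pm1}])$ with $\partial_\pm\omega=\pm[k]$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:gluing} to $\perf(k[u])$ and $\perf(k[u^{-1}])$. We obtain a graded projective line $\cK$, with a quotient functor to $\perf(k[u^{\pm1}])$ whose kernel is $\cT_+\times\cT_-$ and whose boundary morphism is $(\partial_+,\partial_-)$. The functor $\hom(\cO,-)\colon\cK\to\perf(k)$ restricts to $\ell_\pm$, which gives the first claim. The two modules $k$ are cones of morphisms from even shifts of $\cO(-1)$ to $\cO$. So they have the same class in $K_0(\cK)$, which gives the second claim.
\end{proof}

\begin{proposition}\label{prop:charts}
Let $\delta\equiv2\pmod4$ be sufficiently large. There exist a positive chart $r_+$ and a negative chart $r_-$,
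$$r_\pm=(r_{\pm,0},r_{\pm,1},r_{\pm,2})\colon\cR_\pm\too\cB[u^{\pm1}]=\cX[u^{\pm1}]^{\times3}\,,$$
a morphism $\mu\colon U(\cX[u^{\pm1}])\to\one[1]$, and classes $z_\pm,w_\pm\in K_1(\cR_\pm)$ and $h\in K_1(\cX[u^{\pm1}])$ such that:
\begin{itemize}
\item[(i)] $\mu\circ r_{\pm,0}=\mu\circ r_{\pm,1}$;
\item[(ii)] $r_+z_+-r_-z_-=(0,0,h)$ and $r_+w_+=r_-w_-=(-h,0,h)$;
\item[(iii)] $\mu(r_{-,1}z_-)=1$.
\end{itemize}
\end{proposition}
\begin{proof}
The lower bounds imposed on $\delta$ below depend only on $X$ and $x$. Fix a sign, write $v:=v_\pm$ and $\cT:=\cT_\pm$, and take $\psi\colon\cC\to\cB$ as in Lemma \ref{lem:spherical}, with $m=2\pm\delta$.

\smallskip\noindent{\em Step 1: an embedding of $\cB\otimes\cT$ in $\cC$.}
The endomorphism dg algebra of $k\in\cT$ is $\Lambda:=k[\xi]/(\xi^2)$, with $\xi$ of degree $e:=1\pm\delta$. The Hochschild cohomology of $\cB$ lies in degrees $[0,2\dim X]$. By \eqref{eq:spherical}, the cone of $\id\to\psi\psi^L$ is $[-e]$. For large $\delta$ the connecting morphism, which has degree $2\pm\delta$, vanishes. So $\psi\psi^L\simeq\id\oplus[-e]$. The dg algebra $\hom(\psi^L,\psi^L)\simeq\hom(\id,\psi\psi^L)$ therefore has its cohomology in degrees
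\begin{equation}\label{eq:range}
[0,2\dim X]\cup[e,e+2\dim X]\,.
\end{equation}
The algebra $\Lambda$ has a free resolution with generators $\xi_n$, $n\geq1$, of degree $1\pm n\delta$, and with $d\xi_n=-\sum_{0<i<n}\xi_i\xi_{n-i}$. Send $\xi_1$ to a cocycle representing the inclusion of the summand $[-e]$. The obstruction to defining the image of $\xi_n$, $n\geq2$, has degree $2\pm n\delta$, which is outside \eqref{eq:range}. We obtain a morphism from $\Lambda$ to $\hom(\psi^L,\psi^L)$, hence a functor $\cB\otimes\cT\to\cC$ sending $b\otimes k$ to $\psi^Lb$. It is fully faithful because $\psi\psi^L\simeq\id\oplus[-e]$. We identify $\cB\otimes\cT$ with its image. By \eqref{eq:serre} and \eqref{eq:spherical}, $S_\cC\psi^L\simeq\psi^LS_\cB[m-1]$. So $S_\cC$ maps $\cB\otimes\cT$ onto itself.

\smallskip\noindent{\em Step 2: the chart.}
Since $v$ has non-zero degree, Koszul duality identifies $\perf(k[v])$, through the restricted Yoneda functor, with the category $\Fun(\cT^\op,\perf(k))$ of $\Lambda$-modules with finite dimensional cohomology. As $\cB$ is smooth proper, we get
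$$\cB[v]\simeq\Fun(\cT^\op,\cB)\simeq\Fun((\cB\otimes\cT)^\op,\perf(k))\,.$$
The restricted Yoneda functor of $\cC$ is thus a functor $\rho\colon\cC\to\cB[v]$ which restricts to the inclusion on $\cB\otimes\cT$. Passing to quotients, we define
$$r_\pm\colon\cR_\pm:=\cC/(\cB\otimes\cT)\too\cB[v]/(\cB\otimes\cT)=\cB[u^{\pm1}]\,.$$
The dg category $\cR_\pm$ is smooth. We claim that $\rho$ induces isomorphisms
\begin{equation}\label{eq:ff}
\hom_\cC(c,t)\simeq\hom_{\cB[v]}(\rho c,t)\qquad\text{for }c\in\cC,\ t\in\cB\otimes\cT\,.
\end{equation}
Indeed, write $t=S_\cC t'$ with $t'\in\cB\otimes\cT$. Then $\rho t$ is the module $\hom(t',-)^\ast$, and composition with the trace $\hom(t',t)\to k$ identifies both sides with $\hom_\cC(t',c)^\ast$.

Let $c,c'\in\cC$. The objects $c'$ and $\rho c'$ define the same ind-object $M$ of $\cB\otimes\cT$. The fibres of the two morphisms
$$\hom_\cC(c,c')\to\hom_{\cR_\pm}(c,c')\qquad\text{and}\qquad\hom_{\cB[v]}(\rho c,\rho c')\to\hom_{\cB[u^{\pm1}]}(r_\pm c,r_\pm c')$$
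are $\hom(c,M)$ and $\hom(\rho c,M)$, and these agree by \eqref{eq:ff}. So the two morphisms form a homotopy cartesian square. In this square, $\hom_\cC(c,c')$ is perfect over $k$, the complex $H:=\hom_{\cB[v]}(\rho c,\rho c')$ is perfect over $k[v]$, and the second morphism is $H\to H[v^{-1}]$. For the sign $+$, the degree of $v$ is negative. Then $H$ is bounded above, and the fibre of $H\to H[v^{-1}]$ is bounded below and finite dimensional in each degree. This gives condition (ii) of a positive chart. For the sign $-$ the bounds are reversed.

Let $\kappa\colon\cB[v]\simeq\Fun(\cT^\op,\cB)\to\cB$ be the evaluation at $k$. Then
\begin{equation}\label{eq:kappa}
\kappa\rho\simeq\psi\qquad\text{and}\qquad\kappa(b\otimes k[v])\simeq b[-e]\,.
\end{equation}
An object of $\cB[v]$ with image $b$ under $\kappa$ is given by an $A_\infty$-morphism from $\Lambda^\op$ to the minimal model of $\hom(b,b)$. Its components are elements of degrees $1\pm n\delta$, $n\geq1$. For $b=\psi_{j,\id}(x)$ and large $\delta$ they all vanish. Therefore
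\begin{equation}\label{eq:free}
\rho(\iota_jx)\simeq\psi_{j,\id}(x)[e]\otimes k[v]\qquad(j=1,2)\,.
\end{equation}
As $x$ generates $\cX$, the image of $r_\pm$ generates $\cB[u^{\pm1}]$. So $r_\pm$ is a chart.

\smallskip\noindent{\em Step 3: the morphism $\mu$.}
Let $\chi_x\colon U(\cX)\to\one$ be induced by $\hom(x,-)$. Using Lemma \ref{lem:residue}, put
$$\mu:=\chi_x\otimes\ell_+\partial_+=-\chi_x\otimes\ell_-\partial_-\,.$$
The boundary morphism $U(\cR_\pm)\to U(\cB\otimes\cT)[1]$ equals $(\id\otimes\partial_\pm)\circ r_\pm$, and its composite with the morphism to $U(\cC)[1]$ is zero. Compose further with the functor $\hom(\iota_1x,-)\colon\cC\to\perf(k)$. By \eqref{eq:ff} and \eqref{eq:free}, the restriction of this functor to $\cB\otimes\cT$ induces $(\chi_x,-\chi_x,0)\otimes\ell_\pm$, up to sign. This proves (i).

\smallskip\noindent{\em Step 4: the classes.}
We first show that $K_1(\cX)\to K_1(\cX[v])$ is bijective for large $\delta$. It is split injective. Choose an affine open cover of $X$, and take $\delta$ larger than the number of its members. By Zariski descent, it suffices to show that $K_i(A)\simeq K_i(A[v])$ for $A$ regular Noetherian and $1\leq i\leq\delta$. If $v$ has degree $-\delta$, this is Waldhausen's connectivity estimate \cite[Prop.~1.1]{Waldhausen}. If $v$ has degree $\delta$, it follows from the theorem of Burklund--Levy \cite[Thm.~1.1]{BL}: if $R$ is a coconnective ring such that $\pi_0R$ is regular coherent and $\tau_{\leq-1}R$ has Tor-amplitude $\leq-1$ over $\pi_0R$ (in homological indexing), then $\pi_0R\to R$ is an equivalence on connective $K$-theory.

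Call a class in $K_1(\cB[u^{\pm1}])$ {\em constant} if it comes from $K_1(\cB)$. By the preceding paragraph and the localization sequence, the constant classes form the kernel of $\id\otimes\partial_\pm$. By Lemma \ref{lem:spherical}(ii), there is a class $z_\pm\in K_1(\cR_\pm)$ with boundary $\pm(y,y,y)\otimes[k]$. Then $r_\pm z_\pm-(y,y,y)\otimes\omega$ is constant. Hence $\mu(r_{-,1}z_-)=\chi(x,y)=1$, which is (iii), and the class $r_+z_+-r_-z_-$ is constant.

By \eqref{eq:kappa}, $\kappa$ induces on $K_1$ the negative of the inverse of $K_1(\cB)\to K_1(\cB[v])$. Applying $\rho\iota_1$ and $\rho\iota_2$ to $K_1(\cX)$, we see that the image of $r_\pm$ on $K_1$ contains all constant classes of the form $(b,-b,0)$ or $(b,0,-b)$. We may therefore modify $z_+$ so that $r_+z_+-r_-z_-=(0,0,h)$ for some $h$ coming from $K_1(\cX)$, and then choose $w_\pm$ as in (ii).
\end{proof}

\subsection*{Mapping tori}
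\begin{proposition}\label{prop:torus}
Let $\Phi$ be an autoequivalence of a smooth proper dg category $\cY$. The cone of $\id-\Phi\colon U(\cY)\to U(\cY)$ belongs to $\NChow(k)$.
\end{proposition}
\begin{proof}
Put $\cY':=\cY\otimes\perf(\bbP^1)$, and consider its autoequivalences
$$\Phi_0:=\id\,,\qquad\Phi_1:=\Phi\otimes\id\,,\qquad\Phi_2:=\id\otimes(-\otimes\cO(1))\,.$$
The functors $(r_{+,j}\otimes\id)_j$ on $\cR_+\otimes\cY'$ and $(r_{-,j}\otimes\Phi_j)_j$ on $\cR_-\otimes\cY'$ are a positive and a negative chart. By Proposition \ref{prop:gluing}, their fibre product $\cA$ is smooth proper, and $U(\cA)$ is the fibre of the morphism
$$D\colon\big(U(\cR_+)\oplus U(\cR_-)\big)\otimes U(\cY')\too\bigoplus_{j=0}^2U(\cX[u^{\pm1}])\otimes U(\cY')$$
with components $D_j=(r_{+,j}\otimes\id,\,-r_{-,j}\otimes\Phi_j)$. We show that the endomorphism $\id-\Phi$ of $U(\cY)[1]$ is a retract of $D$.

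Let $o,p\in K_0(\bbP^1)$ be the classes of $\cO$ and of a rational point. Tensoring with $\cO(1)$ fixes $p$ and sends $o$ to $o+p$. Put $z:=r_{+,1}z_+=r_{-,1}z_-$. Define morphisms $s$ and $s'$ from $U(\cY)[1]$ to the source and to the target of $D$ by
$$s_\pm:=z_\pm\otimes\id\otimes\,p+w_\pm\otimes\id\otimes\,o\,,\qquad s':=(0,\ z\otimes\id\otimes\,p,\ 0)\,.$$
Proposition \ref{prop:charts}(ii) gives
$$D_0s=0\,,\qquad D_1s=z\otimes(\id-\Phi)\otimes p\,,\qquad D_2s=h\otimes\id\otimes\big(p+o-(o+p)\big)=0\,.$$
Hence $Ds=s'(\id-\Phi)$. Let $\chi_\cO\colon U(\perf(\bbP^1))\to\one$ be induced by global sections. Define morphisms $\pi$ and $\pi'$ from the source and from the target of $D$ to $U(\cY)[1]$ by
$$\pi:=(0,\ \mu r_{-,1}\otimes\id\otimes\chi_\cO)\,,\qquad\pi':=(\mu\otimes\id\otimes\chi_\cO)\circ(\mathrm{pr}_1-\mathrm{pr}_0)\,.$$
Proposition \ref{prop:charts}(i) gives $\pi'D=(\id-\Phi)\pi$. Items (ii) and (iii) give $\pi s=\id$ and $\pi's'=\id$.

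Complete $(s,s')$ and $(\pi,\pi')$ to morphisms of distinguished triangles. Their composite is the identity on two terms, hence an isomorphism on the third. So the fibre of $(\id-\Phi)[1]$, which is $\cone(\id-\Phi)$, is a direct summand of $U(\cA)$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:cones}}
Proposition \ref{prop:torus}, with $\Phi=\id$, shows that $\NChow(k)$ is closed under $[1]$. Being closed under duals, it is also closed under $[-1]$.

Let $f$ be a morphism of $\NChow(k)$. To show that $\cone(f)\in\NChow(k)$, we may replace $f$ by any morphism of which it is a direct summand. So we may assume that $f$ is an endomorphism of $U(\cA)$, with $\cA$ smooth proper. Write $f=\sum\lambda_if_i$, where the $f_i$ are functors and the $\lambda_i$ lie in a number field. Replacing each $\lambda_i$ by its matrix in the regular representation of that field over $\bbQ$, we obtain an endomorphism of $U(\cA\times\cdots\times\cA)$ with rational coefficients which has $f$ as a direct summand. Clearing denominators, we may assume that $f$ is a functor $\cA\to\cA$.

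For an endofunctor $\phi$ of $\cA$, put $\phi^t:=S_\cA\phi^L$. The functor $q:=\id\oplus S_\cA$ satisfies $q^t\simeq q$. Let $\cY$ be the upper triangular dg category generated by four copies $\iota_i\colon\cA\to\cY$ of $\cA$, with $\hom(\iota_ia,\iota_jb)=\hom(a,\phi_{ij}b)$ for $i<j$. Here
$$\phi_{12}=\phi_{34}=q\,,\qquad\phi_{24}=f\,,$$
the other $\phi_{ij}$ are zero, and the composite of two off-diagonal morphisms is zero. The dg category $\cY$ is smooth proper. The morphisms $(\iota_j)\colon U(\cA)^{\oplus4}\to U(\cY)$ and $(\iota_i^R)\colon U(\cY)\to U(\cA)^{\oplus4}$ are isomorphisms, and \eqref{eq:serre} gives $\iota_i^RS_\cY\iota_j\simeq(\iota_j^R\iota_i)^t$. Under these isomorphisms, $\id+S_\cY$ is therefore the first of the two matrices
$$\begin{pmatrix}q&q&0&0\\ q&q&0&f\\ 0&0&q&q\\ 0&f^t&q&q\end{pmatrix}\,,\qquad\qquad\begin{pmatrix}q&0&0&0\\ 0&0&0&f\\ 0&0&q&0\\ 0&f^t&0&0\end{pmatrix}\,.$$
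Row and column operations turn it into the second. So $\cone(f)$ is a direct summand of $\cone(\id+S_\cY)$. The latter belongs to $\NChow(k)$ by Proposition \ref{prop:torus}, applied to $\Phi=S_\cY[1]$. \qed

\section{Symbols and numerical motives}\label{sec:symbols}
Let $L/k$ be a finite Galois extension with group $\Gamma$. The object $U(L)$ is a commutative algebra in $\Mot(k)$ with an action of $\Gamma$. So $\bK:=\hom(\one,U(L))$ is a $\Gamma$-equivariant $E_\infty$-algebra over $F$, with $H^{-n}(\bK)=K_n(L)$. Since $F$ has characteristic zero, we may represent such algebras by commutative dg algebras with an action of $\Gamma$.

\subsection*{Systems of symbols}
\begin{definition}\label{def:system}
Let $d\in\{1,2\}$. A {\em system of symbols} is a pair $W=(W_d,W_{d+1})$ of finite dimensional representations of $\Gamma$, together with a morphism of $\Gamma$-equivariant $E_\infty$-algebras
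$$F\oplus W_d[d]\oplus W_{d+1}[d+1]\too\bK$$
from the trivial square-zero extension, such that the induced maps
$$W_d\too K_d(L)\qquad\text{and}\qquad W_{d+1}\too K_{d+1}(L)/(K_1(L)\cdot W_d)$$
are injective.
\end{definition}

Subrepresentations of $W_d$ and $W_{d+1}$ form again a system of symbols.

\begin{proposition}\label{prop:symbols}
For every $r\geq1$ there are systems of symbols as follows:
\begin{itemize}
\item[(i)] if $\Kdim(k)\geq1$ and $L=k$, with $d=1$, $W_1=F^r$ and $W_2=0$;
\item[(ii)] if $\Kdim(k)\geq2$ and $L=k$, with $d=1$ and $W_1=W_2=F^r$;
\item[(iii)] if $\Kdim(k)\geq3$ and $L$ is arbitrary, with $d=2$ and $W_2=W_3=F[\Gamma]^r$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose a subfield $k_1\subset k$ isomorphic to $\bbQ$ or $\bbF_p(t)$, and multiplicatively independent elements $a_0,\ldots,a_r\in k_1^\times$. Let $A$ be the trivial square-zero extension of $F$ by classes $a_0,\ldots,a_r$ of degree $-1$. Its minimal free model is the Chevalley--Eilenberg algebra of a free Lie algebra on generators of degree $2$, so all generators of this model have odd degree. Since $K_n(k_1)=0$ for even $n>0$ (see \cite[Ch.~IV, V]{Weibel}), there is no obstruction to constructing a morphism from $A$ to the $K$-theory of $k_1$ which sends each $a_i$ to the class of the same name. We get an equivariant morphism $A\to\bK$, with $\Gamma$ acting trivially on $A$. This proves (i).

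In case (ii), put $k_0:=k_1$. In case (iii), put $k_0:=k_1(s)$, with $s\in k$ transcendental over $k_1$. Take $N\subset K_1(L)$ as in Lemma \ref{lem:units} below. The morphism $A\to\bK$ extends to the tensor product of $A$ with the free commutative algebra on $N[1]$ and, in case (iii), on the class of $s$. In this tensor product, put
\begin{align*}
\text{(ii)}\quad&W_1:=\langle a_1,\ldots,a_r\rangle\,,&&W_2:=a_0\cdot N\,;\\
\text{(iii)}\quad&W_2:=a_1\cdot N\,,&&W_3:=a_0\cdot s\cdot N\,.
\end{align*}
All products of these elements vanish, because $a_ia_j=0$ in $A$.

To check injectivity we use three standard facts. A relation in the $K$-theory of a field holds in a finitely generated subfield. A discrete valuation extends to a discrete valuation of any finitely generated extension. The residue map of a valuation which is trivial on a subfield is linear, up to sign, over the $K$-theory of that subfield. Let $0\neq b\in N$.

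In case (ii), suppose that $a_0b\in\sum_{i\geq1}a_iK_1(L)$. Take the residue at a valuation which is trivial on $k_0$ and has $\ord(b)\neq0$. We find that $a_0$ is a linear combination of $a_1,\ldots,a_r$ in $K_1$ of the residue field. This is absurd, since that field contains $k_1$.

In case (iii), the same argument shows that $a_1b\neq0$. Suppose that $a_0sb\in a_1K_2(L)$. A first residue gives $a_0s\in a_1K_1(\kappa)$ for some field $\kappa\supset k_1(s)$. A second residue, at an extension of the $s$-adic valuation, shows that $a_0$ is proportional to $a_1$. This is again absurd.
\end{proof}

\begin{lemma}\label{lem:units}
Let $k_0\subset k$ be an infinite finitely generated subfield over which $k$ is not algebraic. There are a finitely generated $\Gamma$-stable field $k_0\subset L_0\subset L$ and a subrepresentation $N\simeq F[\Gamma]^r$ of $K_1(L_0)$ such that each non-zero $b\in N$ has $\ord(b)\neq0$ for some discrete valuation of $L_0$ which is trivial on $k_0$.
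\end{lemma}
\begin{proof}
Choose $L_0$ so that $\Gamma$ acts faithfully on it and $L_0\cap k$ is not algebraic over $k_0$. Then $L_0$ is a function field in one variable over some field $k'$ with $k_0\subset k'\subset L_0\cap k$. Choose a non-constant function $f\in L_0$ with trivial stabilizer, and for each $a\in k'$ a zero $P_a$ of $f-a$. If $\gamma\neq1$ fixes the place $P_a$, then the non-zero function $\gamma f-f$ vanishes at $P_a$. So almost all of the infinitely many places $P_a$ have trivial stabilizer. Pick $r$ of them, $Q_1,\ldots,Q_r$, in distinct orbits. By weak approximation there are $b_1,\ldots,b_r\in L_0^\times$ such that $b_i$ has order one at $Q_i$ and order zero at all the other places $\gamma Q_j$. Let $N$ be spanned by the $\gamma b_i$.
\end{proof}

\subsection*{Graded modules}
Fix a system of symbols $W$. Let $\cQ$ be the category of finite dimensional $\bbZ$-graded vector spaces $V$ equipped with linear maps
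$$W_i^\ast\too\End^{i+1}(V)\qquad(i=d,d+1)\,.$$
We call the elements of $W_i^\ast$ {\em operators}; they are subject to no relations. Operators act on tensor products by the graded Leibniz rule. With the Koszul sign rule, $\cQ$ is a rigid symmetric monoidal category: it is the category of finite dimensional graded modules over a free Lie superalgebra. The group $\Gamma$ acts on $\cQ$ through $W$. We write $\cQ^\Gamma$ for the category of equivariant objects.

\begin{proposition}\label{prop:embedding}
There is a fully faithful $F$-linear symmetric monoidal functor $\overline{\cQ^\Gamma}\to\NNum(k)$.
\end{proposition}
\begin{proof}
Let $\mathrm{P}$ be the thick subcategory of the derived category of $\Gamma$-equivariant $\bK$-modules generated by $\bK\otimes F[\Gamma]$. It is rigid. Consider the exact lax symmetric monoidal functor
$$\mathrm{P}\too\Mot(k)\,,\qquad M\mapsto(M\otimes_\bK U(L))^{h\Gamma}\,.$$
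It sends the generator to $U(L)$. By the usual transfer argument, it sends $\bK$ to $\one$. It is symmetric monoidal, because on the generator this amounts to $L\otimes_kL\simeq\prod_\Gamma L$. By the definition of $\bK$, it is bijective on morphisms from shifts of $\bK$ to the generator. By rigidity it is fully faithful. By Theorem \ref{thm:cones}, its image lies in $\NChow(k)$. So it suffices to embed $\overline{\cQ^\Gamma}$ in $\overline{\mathrm{P}}$.

Represent $\bK$ by a commutative dg algebra obtained from $F\oplus W_d[d]\oplus W_{d+1}[d+1]$ by freely adjoining representations of $\Gamma$ in negative degrees. Then $\bK^{>0}=0$ and $\bK^0=F$, and $\bK^{-1}$ consists of cocycles. For $V\in\cQ^\Gamma$, the action of the operators is an invariant element $\tau=\tau_d+\tau_{d+1}$ of degree one of $\bK\otimes\End(V)$, with $\tau_i\in W_i\otimes\End^{i+1}(V)$. It is closed and has square zero. Put
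$$\Theta(V):=(\bK\otimes V,\ d_\bK+\tau)\,.$$
The grading of $V$ gives a finite filtration of $\Theta(V)$ with subquotients $\bK\otimes V^n$. So $\Theta$ is a symmetric monoidal functor $\cQ^\Gamma\to\mathrm{P}$. Base change along the augmentation $\bK\to F$ is a symmetric monoidal functor $\lambda$ from $\mathrm{P}$ to graded representations of $\Gamma$, and $\lambda\Theta$ is the forgetful functor.

We claim that for every morphism $f\colon\Theta(V')\to\Theta(V)$, the linear map $\lambda(f)$ commutes with the operators. By duality we may assume that $V'=\one$. Then $f$ is represented by a cocycle $\sum_{n\geq0}v_n$, with $v_n\in\bK^{-n}\otimes V^n$, and $\lambda(f)=v_0$. The components of the cocycle condition in $\bK^{-d}\otimes V$ and $\bK^{-d-1}\otimes V$ are
$$d_\bK v_{d+1}+\tau_dv_0=0\,,\qquad d_\bK v_{d+2}+\tau_dv_1+\tau_{d+1}v_0=0\,.$$
The two injectivity conditions of Definition \ref{def:system} give $\tau_dv_0=0$ and $\tau_{d+1}v_0=0$. This proves the claim.

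Both $\lambda$ and $\Theta$ preserve traces. Since $\lambda$ kills $f-\Theta\lambda(f)$, this morphism is negligible. For a morphism $g\colon V\to V'$ of $\cQ^\Gamma$ we have $\tr(\Theta(g)f)=\tr(g\lambda(f))$, so $\Theta(g)$ is negligible if and only if $g$ is. Hence $\Theta$ induces a fully faithful functor $\overline{\cQ^\Gamma}\to\overline{\mathrm{P}}$.
\end{proof}

\begin{remark}[Equivariant objects]\label{rk:equivariant}
We have $\overline{\cQ^\Gamma}\simeq(\overline{\cQ})^\Gamma$. Indeed, by averaging, an equivariant morphism is negligible in $\cQ^\Gamma$ if and only if it is negligible in $\cQ$. As taking invariants is exact, we get a fully faithful functor. It is essentially surjective because every equivariant object is a summand of an induced one.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
If $G$ occurs over $k$, then all endomorphism algebras in $\Rep(G,\epsilon)$ are semi-simple. So $\Rep(G,\epsilon)$ is semi-simple, and $G$ is linearly reductive. Conversely, let $G$ be a linearly reductive supergroup as in (i), (ii) or (iii). A quotient of a supergroup which occurs also occurs, so we are free to replace $G$ by a cover.

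A connected linearly reductive supergroup is the product of a connected reductive group and of supergroups $\SOSp(1|2n)$; see \cite{DH,Weissauer} and \cite[Thm.~1.1]{Sherman}. Hence the identity component $G^\circ$ is a quotient of $Z\times S$, where $Z$ is its connected centre, a torus, and $S$ is the simply connected cover of its derived supergroup. Thus $S$ is the product of a simply connected semi-simple group and of supergroups $\SOSp(1|2n)$. Fix a maximal torus, and a Borel subgroup containing it, in the even part of $G^\circ$. Their common normalizer meets every component of $G$. By \cite[Lem.~5.11]{BS}, it contains a finite subgroup $\Gamma$ with the same property; if $G$ is connected we take $\Gamma=1$. Then $G$ is a quotient of $(Z\times S)\rtimes\Gamma$. The character lattice of $Z$ embeds in a free $\bbZ[\Gamma]$-module. We may therefore assume that
$$G=(\bbG_m^I\times S)\rtimes\Gamma\,,$$
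where $I$ is a finite free $\Gamma$-set, and where $\Gamma$ preserves a maximal torus of $S$ and permutes the simple roots. In case (i), $I$ is empty and there are no odd roots.

Put $d=1$ in cases (i) and (ii), and $d=2$ in case (iii). There is a unique cocharacter $w$ of the maximal torus of $S$ with value $2d$ on the even simple roots and value $3$ on the odd ones. On the semi-simple factor it is $d$ times the sum of the positive coroots. The simple roots of $\SOSp(1|2n)$ are the even roots $\delta_i-\delta_{i+1}$ and the odd root $\delta_n$, and there $\langle\delta_i,w\rangle=3+2d(n-i)$, which is odd. The cocharacter $w$ is fixed by $\Gamma$. It follows that $\epsilon:=w(-1)$ is a parity element of $G$.

Let $W_{2d-1}^\ast$ be the sum of the even simple root spaces of $S$. Let $W_2^\ast$ be the sum of the odd simple root spaces and of the permutation representation with basis $\{\xi_i,\xi_i'\}_{i\in I}$. Choose a Galois extension $L/k$ with group $\Gamma$. By Proposition \ref{prop:symbols}, the representations $W_{2d-1}$ and $W_2$ underlie a system of symbols. By Proposition \ref{prop:embedding} and Remark \ref{rk:equivariant}, it suffices to construct a $\Gamma$-equivariant fully faithful symmetric monoidal functor
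\begin{equation}\label{eq:functor}
\Rep(\bbG_m^I\times S,\epsilon)\too\overline{\cQ}\,,
\end{equation}
since the equivariant objects of the source form the category $\Rep(G,\epsilon)$.

Grade each object of $\Rep(S,\epsilon)$ by $w$. Let the simple root spaces act on it through the Lie superalgebra of $S$, and let the $\xi_i$ and $\xi_i'$ act as zero. This defines a $\Gamma$-equivariant symmetric monoidal functor $\Rep(S,\epsilon)\to\cQ$.

For $i\in I$, let $\Omega_i\in\cQ$ have as a basis a vector $e$ of degree $-3$ and the two vectors $\xi_ie$ and $\xi_i'e$ of degree $0$; the root spaces and the $\xi_j,\xi_j'$ with $j\neq i$ act as zero. By Lemma \ref{lem:invertible} below, $\Omega_i$ is invertible in $\overline{\cQ}$, with trivial symmetry. An $F$-linear symmetric monoidal functor out of $\Rep(\bbG_m^I)$ is the same thing as an $I$-indexed family of such objects. Since $\Gamma$ permutes the $\Omega_i$, we obtain a $\Gamma$-equivariant symmetric monoidal functor $\Rep(\bbG_m^I)\to\overline{\cQ}$. We define \eqref{eq:functor} as the tensor product of these two functors.

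The source of \eqref{eq:functor} is semi-simple and rigid. So the functor is fully faithful as soon as there is no non-zero morphism from $\one$ to the image of a non-trivial simple object. Such an image is represented by
$$M=\Big(\bigotimes_{i\in I}\Omega_i^{\otimes n_i}\Big)\otimes V\,,$$
where $V\in\Rep(S,\epsilon)$ is simple, negative powers stand for powers of the dual, and either $V$ is non-trivial or some $n_i$ is non-zero. Let $m\in M$ be killed by all operators, and let $\varphi\colon M\to F$ vanish on the images of all operators. We must show that $\varphi(m)=0$.

Suppose that $V$ is non-trivial. Let $\mathfrak n$ be the subalgebra generated by the simple root spaces. Then $V^{\mathfrak n}$ is the highest weight space of $V$, while $V/\mathfrak nV$ has the lowest weight. These weights differ, so $V^{\mathfrak n}\subset\mathfrak nV$. Hence $m\in\mathfrak nM$ and $\varphi(m)=0$.

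Suppose that $n:=n_i\neq0$. Passing to duals if necessary, we may assume that $n>0$. Write $M=\Omega_i^{\otimes n}\otimes M'$, where $\xi_i$ and $\xi_i'$ act as zero on $M'$. Let $\Omega_i^0$ be the degree zero part of $\Omega_i$. For $t\in(\Omega_i^0)^{\otimes(n-1)}\otimes M'$ we have
$$\xi_i(e\otimes t)=\xi_ie\otimes t\qquad\text{and}\qquad\xi_i'(e\otimes t)=\xi_i'e\otimes t\,.$$
So $\varphi$ vanishes on $(\Omega_i^0)^{\otimes n}\otimes M'$. On the other hand, $\xi_i$ is a differential on $M$, and $m$ is a cocycle. By the K\"unneth formula, $m$ is congruent modulo $\xi_iM$ to an element of $(\xi_i'e)^{\otimes n}\otimes M'$. Hence $\varphi(m)=0$. This completes the proof of Theorem \ref{thm:main}. \qed

\begin{lemma}\label{lem:invertible}
Let $V\in\cQ$, and let $\xi$ be an operator of odd degree with $\xi^2=0$ on $V$. Assume that the cohomology of $(V,\xi)$ is one-dimensional and of degree zero. Then $V$ is invertible in $\overline{\cQ}$, and the symmetry of $V\otimes V$ is the identity in $\overline{\cQ}$.
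\end{lemma}
\begin{proof}
The categorical dimension of $V$ is $1$, so $V\otimes V^\ast\simeq\one\oplus V'$ in $\cQ$. By the K\"unneth formula, $\xi$ is an acyclic differential on $V'$. Every endomorphism of $V'$ commutes with $\xi$, and so has trace zero. Hence $V'=0$ in $\overline{\cQ}$. Finally, the symmetry of an invertible object is the multiplication by its dimension.
\end{proof}

\subsection*{Proof of Corollary \ref{cor:sign}}
Let $M\in\NNum(k)$ be the image of the standard representation of $\SOSp(1|2)$. It is simple, it has dimension $-1$, and it is not invertible. After a change of signs its dimension is $\pm1$. In a Tannakian category dimensions are non-negative and objects of dimension $1$ are invertible. This proves (i).

No symmetric power and no exterior power of $M$ vanishes. In a semi-simple category, every simple summand of a Kimura-finite object is killed by such a power. So (ii) holds for any smooth proper $\cA$ whose numerical motive has $M$ as a summand.

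If $C^+_{\mathrm{nc}}(\cA)$ held, the homological motive of $\cA$ would be the sum of a motive with even realization and a motive with odd realization. As the realization is faithful on homological motives, this motive would be Kimura-finite, and so would its image in $\NNum(k)$. Hence (iii) follows from (ii). \qed

\subsection*{Proof of Theorem \ref{thm:disconnected}}
By Proposition \ref{prop:symbols}(ii), there is a system of symbols with $L=k$, $W_1=0$ and $W_2^\ast=\langle\xi,\xi'\rangle$. Let $V\in\cQ$ have basis $v_{-6},v_{-3},v_0,v_3,v_6$, indexed by degree, with
$$v_{-6}\stackrel{\xi}{\longmapsto}v_{-3}\stackrel{\xi'}{\longmapsto}v_0\stackrel{\xi'}{\longmapsto}v_3\stackrel{\xi}{\longmapsto}v_6$$
as the only non-zero values of $\xi$ and $\xi'$ on this basis. By Lemma \ref{lem:invertible}, $V$ is invertible in $\overline{\cQ}$, with trivial symmetry. After rescaling the dual basis, $V^\ast$ is described by the same diagram. So $V\simeq V^\ast$, and $V\otimes V\simeq\one$ in $\overline{\cQ}$. Since $\xi'v_0\neq0$, we have $\Hom_\cQ(\one,V)=0$, and $V$ is not isomorphic to $\one$ in $\overline{\cQ}$. Hence $V$ generates a full tensor subcategory equivalent to $\Rep(\bbZ/2)$. Proposition \ref{prop:embedding} embeds it in $\NNum(k)$. \qed

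\end{document}
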